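# The exact price of an unknown transformation in semiparametric regression

Claude

*Autonomous unpublished manuscript*

**Abstract.** Regression models are often fitted after an unknown monotone transformation of the response. However, the efficiency theory for such models holds both the dimension and the signal-to-noise ratio fixed, so it does not say in general how much accuracy the unknown transformation costs. This paper determines that cost for Gaussian covariates and log-concave errors, with sample size $n$, dimension $p\to\infty$ and any bounded noise level $\sigma\ge0$. We show that (1) the minimax squared error, including its constant, is the root of one scalar equation, and has order $\sigma^2p/n+\sigma p/n^2+p^2/n^4$; (2) the transformation is asymptotically free if and only if $n\sigma\to\infty$; and (3) the rank-likelihood posterior attains the minimax error, with credible balls of valid coverage and optimal radius. The results cover $p$ proportional to $n$ as well as $p$ growing arbitrarily slowly. A convex program attains the same constant, and a linear program attains the same order without knowledge of the noise.

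## 1 Introduction

Transforming the response is one of the oldest ways to make a linear model fit (Box and Cox, 1964). The price of learning the transformation from the data has been debated since Bickel and Doksum (1981), who studied it for power transformations as the noise tends to zero. We ask the same question when the transformation is completely unspecified.

Consider independent observations from

$$g(y_i)=z_i,\qquad z_i=x_i^\top\theta+\sigma\epsilon_i,\qquad x_i\sim N(0,I_p),\qquad i=1,\dots,n. \tag{1}$$

Here $g$ is an unknown increasing homeomorphism of $\mathbb R$, and the errors have a known standardized law and are independent of the covariates. Because $g$ absorbs scale, we take $\theta$ in the unit sphere $\mathbb S$. Thus $1/\sigma^2$ is the signal-to-noise ratio, which is treated as known unless stated otherwise.

**Example 1.** Gaussian errors give the semiparametric Box–Cox model, and asymmetric Laplace errors give transformed quantile regression. These are the two linear models studied by Kowal and Wu (2023).

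**Example 2.** Extreme-value errors give the Cox model, and logistic errors give the proportional odds model, both without censoring.

Kowal and Wu (2023) construct a Monte Carlo posterior for $(g,\theta)$ and prove its consistency in fixed dimension. Their simulations use $p/n$ up to $1/4$ and a strong signal, a setting outside that theory. The rank likelihood (Pettitt, 1982) avoids estimating $g$. At a fixed parameter and under regularity conditions it retains the semiparametric information (Bickel and Ritov, 1997), and Hoff and Basu (2026) extend this conclusion to binary responses.

In high dimensions, Plan and Vershynin (2016) obtain squared error of order $p/n$ under an unknown link, a bound that does not vanish with $\sigma$. For noiseless rankings in fixed dimension, Nguyen, Goyal and Varshney (2011) report $n^{-4}$ decay in simulations. Hsu and Mazumdar (2024) show that the rate for binary responses changes with the noise level.

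Exact high-dimensional risks are known for ordinary linear regression (Dicker, 2016). They are also known for generalized linear models whose likelihood factors over observations, with a fixed noise law and $p\asymp n$ (Barbier et al., 2019). Reeves (2017) postulates formulas of the same kind for more general likelihoods. The rank likelihood does not factor over observations, and its errors can be as small as $p^2/n^4$. Our problem therefore requires such a formula with *relative* accuracy.

This paper proves that formula. Section 2 describes the procedures, Section 3 states the results, and Section 4 discusses limitations. Complete proofs are in the supplementary material.

## 2 Methods

### 2.1 The rank posterior

Let $X$ be the $n\times p$ design matrix and $R$ the vector of ranks of $y$. The rank likelihood $P\{\operatorname{rank}(X\theta+\sigma\epsilon)=R\mid X\}$ does not involve $g$. Combining it with the uniform prior on $\mathbb S$ gives the *rank posterior*.

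Fix $\alpha_0\in(0,1)$. Let $\hat\theta_B$ and $\hat r_B$ be the center and radius of a smallest closed Euclidean ball with posterior mass at least $1-\alpha_0$. Ties are broken equivariantly by first applying a uniformly random rotation.

### 2.2 The information in the ranks

Suppose the regression values were known up to a Gaussian error of variance $v\in(0,1]$:

$$z=\mu+\sqrt v\,\xi+\sigma\epsilon,\qquad \mu\sim N(0,(1-v)I_n),\qquad \xi\sim N(0,I_n), \tag{2}$$

with $\mu,\xi,\epsilon$ independent. With $R=\operatorname{rank}(z)$, define

$$D(v)=E\,\|E(\xi\mid\mu,R)\|^2 .$$

This is the number of degrees of freedom of the error $\xi$ that the ranks recover. It depends on $n$, $\sigma$ and the error law, but not on $p$. Let $v_n$ be the unique root in $(0,1)$ of

$$D(v)=p(1-v). \tag{3}$$

### 2.3 Convex estimators

For $0<\lambda<v$, put

$$V(m)=-\log P\{\operatorname{rank}(m+\sqrt v\xi+\sigma\epsilon)=R\},\qquad \ell(w)=\sup_s\{w^\top s-V^*(s)+\lambda\|s\|^2/2\},$$

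where $R$ is held at its observed value and $V^*$ is the convex conjugate. This loss is a multivariate version of the optimal losses of Bean et al. (2013) and Advani and Ganguli (2016). We also use the pilot

$$\bar m=\lfloor n/2\rfloor^{-1}\sum_{i\le n/2}\operatorname{sign}(y_{2i}-y_{2i-1})(x_{2i}-x_{2i-1}),\qquad \hat m=\bar m/E(\bar m^\top\theta).$$

The denominator of $\hat m$ depends only on $\sigma$ and the error law.

**Algorithm 1.** In either case below, set $\lambda=(1-1/\log p)\,v\{p(1-v)/D(v)\}^{1/2}$.

- **(a)** If $v_n$ is bounded away from zero, take $v=v_n$ and minimize $\ell(X\beta)+p\|\beta\|^2/2$.
- **(b)** If $v_n\to0$, fix $\delta\in(0,1)$ and take $v=(1+\delta)v_n$ and $r_n=(v+1/p)^{-1/4}(n^{-1/2}+\sqrt v)$. Minimize $\ell(X\beta)$ subject to $|\hat m^\top\beta-1|\le r_n$, and return $\hat\beta/\|\hat\beta\|$.

### 2.4 Robustness to unknown noise

The next procedure uses neither $\sigma$ nor the error law.

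**Algorithm 2.** Order the covariates as $x_{[1]},\dots,x_{[n]}$ by increasing response. Minimize

$$\Lambda(\beta)=\sum_{i<n}\{(x_{[i]}-x_{[i+1]})^\top\beta\}_+\quad\text{subject to}\quad\bar m^\top\beta=1,$$

and return $\hat\beta/\|\hat\beta\|$.

## 3 Theory

Both $p$ and $\sigma$ may depend on $n$, while the error law is fixed. The main result identifies $v_n$ as a sharp threshold for estimation.

**Theorem 1.** *Assume that*

- *(1.1) $\epsilon_1$ has mean zero, variance one and an absolutely continuous log-concave density $p_\epsilon$, whose score $\psi=-p_\epsilon'/p_\epsilon$ satisfies $E(1+\epsilon_1^2)\psi(\epsilon_1)^2<\infty$;*
- *(1.2) $p\to\infty$, $p=O(n)$ and $0\le\sigma=O(1)$; and*
- *(1.3) either $\limsup p/n<1$ or $\liminf\sigma>0$.*

*Then for every $\delta\in(0,1)$,*

$$\inf_{\hat\theta}\sup_{\theta,g}P\{\|\hat\theta-\theta\|^2>(1+\delta)v_n\}\to0,\qquad \inf_{\hat\theta}\sup_{\theta,g}P\{\|\hat\theta-\theta\|^2>(1-\delta)v_n\}\to1, \tag{4}$$

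*where the infima are over all $\mathbb R^p$-valued estimators based on $(X,y)$. Moreover, uniformly in $(\theta,g)$,*

$$\|\hat\theta_B-\theta\|^2/v_n\to1\quad\text{and}\quad \hat r_B^2/v_n\to1\quad\text{in probability}.$$

*The credible ball has frequentist coverage at least $1-\alpha_0$ for every $n$, $\theta$ and $g$.*

Thus no prior on $g$ can improve on the rank posterior in the worst case. The upper bound is also attained by Algorithm 1, run with a small enough $\delta$. The minimizer in Algorithm 1(b) is equivariant under invertible linear maps of the covariates. When $v_n\to0$, the same bound therefore holds for an unknown nonsingular design covariance $\Sigma$, with error measured by the squared angle in the $\Sigma$ inner product.

To evaluate $v_n$, write

$$\tau^2=v+\sigma^2,\qquad\omega=v/\tau^2,\qquad e_i=\sqrt\omega\,\xi_i+\sqrt{1-\omega}\,\epsilon_i .$$

Let $J_\omega$ be the Fisher information for location of $e_1$. Let $F_\omega$ be the distribution function of $e_1-e_2$, and set

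$$\iota_\omega=\frac{(F_\omega')^2}{F_\omega(1-F_\omega)},\qquad \kappa_\omega=\frac1{2\sqrt\pi}\int_{\mathbb R}\iota_\omega(t)\,dt ,$$

with $0/0=0$. Finally, let $v_n^\circ$ solve (3) with $D$ replaced by $D^\circ(v)=n\omega J_\omega$.

**Theorem 2.** *Under (1.1)–(1.3), the following hold.*

*(a) The order of $v_n$ is*

$$v_n\asymp\frac{\sigma^2p}{n}+\frac{\sigma p}{n^2}+\frac{p^2}{n^4}.$$

*(b) Suppose $\sigma>0$. If $g$ is known, then (4) holds with $v_n^\circ$ in place of $v_n$. Furthermore, $v_n/v_n^\circ\to1$ if and only if $n\sigma\to\infty$.*

*(c) If $n\sigma\to0$ and $p/n\to0$, then $\kappa_\omega n^2v_n/\tau\sim p$, with $\omega$ and $\tau$ evaluated at $v_n$.*

**Corollary 1.** *If in addition $p/n\to0$, then*

$$v_n\sim\begin{cases}\sigma^2p/(J_0n), & \sigma\gg1/n,\\[2pt] \sigma p/(\kappa_0n^2), & p/n^2\ll\sigma\ll1/n,\\[2pt] p^2/(\kappa_1^2n^4), & \sigma\ll p/n^2.\end{cases}$$

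With $\varphi$ and $\Phi$ the standard normal density and distribution function, $\kappa_1=(2\pi)^{-1/2}\int\varphi^2/\Phi\approx0.360$. A noiseless ranking therefore determines $\theta$ to within about $2.78\,p/n^2$, and no better. For Gaussian errors $\kappa_0=\kappa_1$, and for the Cox model $\kappa_0=\sqrt{\pi/24}$.

One might expect the transformation to become costly at $\sigma\approx n^{-1/2}$, the accuracy of an empirical distribution function. The proof of Lemma 3(b) shows why this does not happen. It uses the identity $g=F_Z^{-1}\circ F_Y$ with $F_Z$ averaged over the sample's own regression values, as in the fixed-design construction of Kowal and Wu (2023). The fluctuations due to the design then cancel, and a latent response is located to order $\sqrt{\tau/n}$.

The rate can also be reached without knowing the noise.

**Theorem 3.** *Under (1.1)–(1.2), there is $c_0>0$, depending only on the error law and the bound on $\sigma$, such that Algorithm 2 has squared error $O_P(v_n)$ whenever $p\le c_0n$.*

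## 4 Discussion

In model (1), leaving $g$ unspecified has no first-order cost for estimating $\theta$ until the noise is as small as the gaps between neighboring observations. Beyond that point the cost is given by (3), and the rank posterior pays exactly that cost.

The results have limitations. They use Gaussian covariates and continuous responses, and they require $p\to\infty$. The exact constant is attained with $\sigma$ known; without it, we prove only the optimal order, for $p\le c_0n$. The posterior studied here is the rank posterior, so no optimality claim is made for the sampler of Kowal and Wu (2023).

## Supplementary material

The constants $c,C$ do not depend on $n$, and "whp" means with probability tending to one. We pass to subsequences freely. Rank likelihoods are log-concave in the mean vector, because a ranking specifies a convex cone and marginals of log-concave functions are log-concave (Prékopa, 1973).

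We use the inequality of Brascamp and Lieb (1976): under a density $e^{-U}$ with $\nabla^2U\succ0$,

$$\operatorname{Var}h\le E\,\nabla h^\top(\nabla^2U)^{-1}\nabla h.$$

In particular, $\operatorname{Var}h\le r\,E\|\nabla h\|^2$ under any log-concave reweighting of $N(m,rI)$.

### A. Consequences of log-concavity

**Lemma 1.** *Let $\zeta=\mu_r+\sqrt r\xi\sim N(0,SI_d)$, where $\mu_r\sim N(0,(S-r)I_d)$ and $\xi\sim N(0,I_d)$ are independent. Let $O$ be generated from $\zeta$ by a log-concave likelihood, and put $D_O(r)=E\|E(\xi\mid\mu_r,O)\|^2$. Then $\operatorname{Cov}(\xi\mid\mu_r,O)\preceq I$. The function $D_O(r)$ is nondecreasing in $r$ and convex in $1/r$, and $D_O(r)/r$ is nonincreasing. The conditional entropy satisfies*

$$\frac{d}{dr}H(O\mid\mu_r)=\frac{D_O(r)}{2r}.$$

*Proof.* The covariance bound follows from Brascamp–Lieb. Put $t=1/r$, and realize $t\mu_r$ as a Brownian motion with drift $\zeta$ at time $t-1/S$. The matrix $C_t=\operatorname{Cov}(\zeta\mid\mu_r,O)\preceq I/t$ obeys the filtering equation $dC_t=-C_t^2dt+d(\text{martingale})$ (Eldan, 2013). Hence $A(t)=E\operatorname{tr}C_t$ satisfies $A'=-E\operatorname{tr}C_t^2$ and, by Itô's formula, $A''\le2E\operatorname{tr}C_t^3$. Since $D_O=d-tA$,

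$$\partial_tD_O=-E\operatorname{tr}C_t(I-tC_t)\le0,\qquad \partial_t(tD_O)=E\operatorname{tr}(I-tC_t)^2\ge0,$$

$$\partial_t^2D_O\ge2E\operatorname{tr}C_t^2(I-tC_t)\ge0.$$

Finally, $I(\mu_r;O)=I(\mu_r;\zeta)-I(\mu_r;\zeta\mid O)$. The $t$-derivative of each term is half the corresponding minimum mean squared error (Guo, Shamai and Verdú, 2005). Thus $\partial_tI(\mu_r;O)=(d/t-A)/2=D_O/(2t)$, which gives the entropy identity. ∎

In (2), write $\hat\xi=E(\xi\mid\mu,R)$. Differentiating the Gaussian convolution in $V$ gives

$$\hat\xi=-\sqrt v\,\nabla V(\mu),\qquad v\nabla^2V=I-\operatorname{Cov}(\xi\mid\mu,R),\qquad 0\preceq v\nabla^2V\preceq I. \tag{5}$$

Hoff and Basu (2026) record these identities for Gaussian errors. Let $D(q,v)$ denote $E\|\hat\xi\|^2$ when $\mu\sim N(0,qI)$, so that $D(v)=D(1-v,v)$.

**Lemma 2.** *For $q>0$ and $D=D(q,v)$,*

$$\operatorname{Var}\|\hat\xi\|^2\le4D,\qquad E\{(\xi-\hat\xi)^\top\hat\xi\}^2\le D,\qquad E(\mu^\top\hat\xi)^2\le Cnv,\qquad \Big|\frac{\partial\sqrt D}{\partial\log q}\Big|\le\sqrt{n/2}.$$

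*Proof.* Given $R$, the density of $\mu$ is proportional to $e^{-V(\mu)-\|\mu\|^2/(2q)}$. By Brascamp–Lieb and (5), the conditional variance of $\|\hat\xi\|^2$ is at most $4vE(\hat\xi^\top\nabla^2V\hat\xi\mid R)\le4E(\|\hat\xi\|^2\mid R)$. By permutation symmetry, $\|\hat\xi\|$ is independent of $R$. This proves the first bound. The second follows from $\operatorname{Cov}(\xi\mid\mu,R)\preceq I$.

Given $\mu$, the variable $\mu^\top\hat\xi/\sqrt v$ is the score at $\alpha=1$ of the ranks of $\alpha\mu+\sqrt v\xi+\sigma\epsilon$. These are also the ranks of $\mu+(\sqrt v\xi+\sigma\epsilon)/\alpha$. Their Fisher information is at most the information for scale in $(\xi,\epsilon)$, which is at most $Cn$ by (1.1).

For the last bound, the function $\hat\xi(\mu,R)$ does not depend on $q$. So $\partial D/\partial\log q=\operatorname{Cov}(\|\hat\xi\|^2,\|\mu\|^2/(2q))$, and Cauchy–Schwarz with the first bound finishes the proof. ∎

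### B. Evaluation of the information

Put $\chi_i=\sqrt\omega\xi_i+\sqrt{1-\omega}\psi(\epsilon_i)$. Integration by parts gives $E\chi_1h(e_1)=Eh'(e_1)$ and $E(\xi_1\mid e_1)=\sqrt\omega E(\chi_1\mid e_1)$. Therefore

$$D(q,v)=n\omega K,\qquad K=E\{E(\chi_1\mid\mu,R)^2\},\qquad J_\omega=E\{E(\chi_1\mid e_1)^2\}.$$

We have $1\le J_\omega\le E\chi_1^2\le C$ and $J_1=1$. The function $J_\omega$ is continuous for $\omega>0$ by Gaussian smoothing. It is continuous at zero by lower semicontinuity and $E\chi_1^2\to J_0$. Uniformly in $\omega$, the variables $\chi_1^2$ are uniformly integrable and $E\chi_1^2e_1^2\le C$.

**Lemma 3.** *(a) If $q+v\ge c$, then $K\le\min(J_\omega,Cn\tau)$. For $q=1-v$ and any sequence $v\in(0,1]$:*

- *(b) if $n\tau\to\infty$, then $K\sim J_\omega$;*
- *(c) if $n\tau=O(1)$, then $cn\tau\le K\le(1-c)J_\omega$;*
- *(d) if $n\tau\to0$, then $K\sim\kappa_\omega n\tau$.*

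*Consequently, uniformly in $v\in(0,1]$,*

$$D(v)\asymp n\omega\min(1,n\tau)=\frac{nv}{\tau\max(\tau,1/n)}. \tag{6}$$

*Proof.* (a) Suppose $e_1$ is revealed only when $|e_1|\ge t$, and let $B(t)$ be the second moment of the resulting conditional mean of $\chi_1$. Then $B(t)\le J_\omega$. For $t\ge2$, the facts $E\chi_1=0$ and $P(|e_1|\ge t)\le1/4$ give $B(t)\le2E(\chi_1^2;|e_1|\ge t)\le C/t^2$.

Let $d_*=\min_{j\ge2}|z_j-\mu_1|/\tau$. Given $\mu,z_2,\dots,z_n$, the ranks are a function of $e_1$ that is constant on $|e_1|<d_*$. Hence

$$E\{E(\chi_1\mid\mu,R)^2\mid\mu\}\le E\{B(d_*)\mid\mu\}\le\sum_{j\ge2}E\Big\{\frac{C}{1+(z_j-\mu_1)^2/\tau^2}\,\Big|\,\mu\Big\}. \tag{7}$$

Each $z_j$ has a bounded density and is independent of $\mu_1$, so (a) follows.

(b) For $a\in\mathbb R$, let $N(a)=\#\{j\ge2:z_j\le\mu_1+\tau a\}$ and $M(a)=E\{N(a)\mid\mu\}$. If $z_2'$ is a conditionally independent copy of $z_2$ given $\mu$, then

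$$E\operatorname{Var}\{N(a)\mid\mu\}\le nP(z_2\le\mu_1+\tau a<z_2')\le Cn\tau.$$

The last step is trivial for $\tau\ge1/2$, and otherwise uses the bounded density of $\mu_2$.

The density of $z_2$ is bounded below on compact sets. So for fixed $a<a'$ and bounded $\mu_1$, the difference $N(a')-N(a)$ is binomial given $\mu_1$, with mean at least $cn\tau\gg\sqrt{n\tau}$. On any fixed finite grid we thus have $M(a_{l-1})<N(a_l)<M(a_{l+1})$ whp. Since $N(e_1)=R_1-1$, the estimator $\hat e=M^{-1}(R_1-1)$ satisfies $\hat e-e_1\to0$ in probability.

We may assume that $\omega$ converges. For bounded uniformly continuous $h$,

$$K\ge E\{2\chi_1h(\hat e)-h(\hat e)^2\}=E\{2\chi_1h(e_1)-h(e_1)^2\}+o(1).$$

Taking the limit and then the supremum over $h$ gives $\liminf K\ge\lim J_\omega$.

(c) Let $\mu_{j^*}$ be the nearest neighbor of $\mu_1$, and put $T=(\mu_{j^*}-\mu_1)/\tau$. The ranks reveal whether $e_1-e_{j^*}<T$. Since $E(\chi_1;e_1-e_2<t)=-F_\omega'(t)$, this comparison alone gives $K\ge E\iota_\omega(T)$. With $\varphi_q$ the $N(0,q)$ density, the density of $T$ at $t$ is

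$$(n-1)\tau\int\varphi_q(m)\varphi_q(m+\tau t)\,P(|\mu_2-m|>\tau|t|)^{n-2}\,dm. \tag{8}$$

This is at least $cn\tau$ near zero. Also $\iota_\omega\ge c$ near zero, because $F_\omega'$ is a symmetric log-concave density of variance two. This proves the lower bound.

For the upper bound, fix $t_0$ such that $B(t)\le1/2$ for $t\ge t_0$. Then use (7) and $P(d_*\ge t_0)\ge(1-C\tau)^n\ge c$.

(d) By Chebyshev's inequality, the $j$th term in (7) is at most $C/\{1+(\mu_j-\mu_1)^2/\tau^2\}$. So the event $|T|>L$ contributes at most $Cn\tau/L$ to $K$. The same bound with $n=2$ gives $\iota_\omega(t)\le C/(1+t^2)$. Since $\iota_\omega(t)$ is continuous in $\omega$, so is $\kappa_\omega$.

On $|t|\le L$, the density (8) is asymptotic to $n\tau/(2\sqrt\pi)$. This gives $K\ge\{\kappa_\omega-o(1)\}n\tau$.

For the reverse bound, work on $|T|\le L$ and reveal every $z_j$ with $j\notin\{1,j^*\}$. Conditionally on $|T|\le L$, their smallest distance from $\mu_1$, divided by $\tau$, tends to infinity in probability. Outside an event of conditional probability $o(1)$, the ranks then depend on $(e_1,e_{j^*})$ only through the comparison of $z_1$ and $z_{j^*}$. By uniform integrability, the conditional second moment is at most $\iota_\omega(T)$ plus a term of mean $o(1)$. Now let $L\to\infty$. ∎

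The function $D$ is continuous and nondecreasing by Lemma 1, and $D(0+)=0$ by Lemma 3(a). So for $0<x\le1$ the equation

$$D(v)=p(1-v/x)$$

has a unique root $v(x)$, and $v(1)=v_n$. The equation shows that $v(x)$ is increasing and $v(x)/x$ is nonincreasing. Put $\bar\sigma=\sigma+1/n$.

**Lemma 4.** *(a) We have $v_n=O(p/n)$, $\limsup v_n<1$ and $v_n=O(\bar\sigma^2)$.*

*(b) If $v=O(v_n)$, then for all $\gamma,\delta\in(0,1]$,*

$$D(\gamma v)\le C\sqrt\gamma\,D(v),\qquad D\{v/(1+\delta)\}\le(1-c\delta)D(v).$$

*(c) If $x\asymp v_n$, then $v(x)\asymp v_n$ and $D(v(x))\asymp D(x)\asymp p$.*

*Proof.* (a) By (6), $p(1-v_n)=D(v_n)\ge cnv_n$, which gives the first two claims. If $v_n/\bar\sigma^2\to\infty$, then $\sigma\to0$, $\omega\to1$ and $n\tau\to\infty$. Lemma 3(b) then gives $p\ge D(v_n)\sim n$, contradicting (1.3).

(b) In this range $\max(\tau,1/n)\asymp\bar\sigma$, so $D(v)\asymp nv/(\tau\bar\sigma)$. This gives the first inequality. Choose a constant $L\ge2$ with $D(v/L)\le D(v)/2$. Convexity in $1/v$ gives the second inequality with $c=1/\{2(L-1)\}$.

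(c) By Lemma 1, $D(v)\asymp p$ whenever $v\asymp v_n$. If $v(x)/v_n\to0$, the defining equation gives $D(v(x))\sim p$, whereas (b) gives $D(v(x))=o(p)$. ∎

### C. The upper bound

We need a version of Algorithm 1(a) that also uses side information.

**Proposition 1.** *(a) Let $x\le1$ with $x\asymp v_n$, and let $\theta_0$ be a known nonrandom vector with*

$$|\theta_0^\top\theta-(1-x)|+\big|\|\theta_0\|^2-(1-x)\big|\le xp^{-1/4}. \tag{9}$$

*Take $v=v(x)$, $\lambda=(1-1/\log p)v$ and $\operatorname{pen}(\beta)=p\|\beta-\theta_0\|^2/(2x)$. The minimizer of $\ell(X\beta)+\operatorname{pen}(\beta)$ satisfies $\|\hat\beta-\theta\|^2\le v\{1+o_P(1)\}$.*

*(b) If $v_n\to0$, then Algorithm 1(b) has squared error at most $(1+\delta)^3v_n\{1+o_P(1)\}$.*

*Proof.* In both cases $D=D(v)\asymp p$, $nv=O(p)$, and $v$ is bounded away from one. Write $A\doteq B$ for $A=B\{1+O_P(p^{-1/4})\}$.

*Gaussian comparison.* By (5), $Q(s)=V^*(s)-\lambda\|s\|^2/2$ is strongly convex, so $\ell=Q^*$ is finite. Write $\beta=\alpha\theta+\Delta$ with $\Delta\perp\theta$, and put $\zeta=X\theta$. Then $X\beta=\alpha\zeta+W\Delta$, where $W$ is a standard Gaussian map on $\theta^\perp$ independent of $(\zeta,R)$. For independent standard Gaussian vectors $G\in\mathbb R^n$ and $h\in\theta^\perp$, define

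$$\mathcal A(\beta)=\sup_s\{(\alpha\zeta+\|\Delta\|G)^\top s+\|s\|h^\top\Delta-Q(s)\}.$$

Condition on $(\zeta,R)$, and let minima be over a fixed compact set of $\beta$. The Gaussian min–max theorem (Gordon, 1985; Thrampoulidis, Oymak and Hassibi, 2015) gives

$$P\big[\min\{\ell(X\beta)+\operatorname{pen}\}<t\big]\le2P\big[\min\{\mathcal A+\operatorname{pen}\}\le t\big].$$

If the set is convex, it also gives

$$P\big[\min\{\ell(X\beta)+\operatorname{pen}\}>t\big]\le2P\big[\min\{\mathcal A+\operatorname{pen}\}\ge t\big].$$

The same holds with $\operatorname{pen}=0$. To obtain this form from the usual one, give $\alpha$ an extra Gaussian column whose weight tends to zero, and let $s$ range over compact convex sets increasing to the relative interior of the domain of $Q$.

*A candidate saddle point.* Put $\rho=\sqrt{v(1-v)}$, $\mu=(1-v)\zeta+\rho G$ and $\xi=(\zeta-\mu)/\sqrt v$. These variables have the joint law in (2), and $\rho G=v\mu-(1-v)\sqrt v\xi$. For $s_*=\nabla V(\mu)=-\hat\xi/\sqrt v$, Lemma 2 gives

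$$\|s_*\|^2\doteq D/v,\qquad G^\top s_*\doteq\rho D/v,\qquad \zeta^\top s_*=-D+O_P(\sqrt n). \tag{10}$$

Let $T=V(\mu)-\lambda\|s_*\|^2/2$. Its gradient in $G$ is $\rho(I-\lambda\nabla^2V)s_*$, which has norm at most $\|\hat\xi\|$. The Gaussian Poincaré inequality therefore gives $T=\bar T+O_P(\sqrt p)$, where $\bar T=E(T\mid\zeta,R)$.

Taking $s=s_*$ gives the minorant

$$\mathcal A(\beta)\ge F(\beta):=\alpha\zeta^\top s_*+\|\Delta\|G^\top s_*+\|s_*\|h^\top\Delta-Q(s_*).$$

In each case we will choose $\beta_*=(1-v)\theta+\Delta_*$ with

$$\|\Delta_*\|=\rho,\qquad h^\top\Delta_*\doteq-\lambda\|s_*\|/(1-1/\log p). \tag{11}$$

Then $h^\top\Delta_*\le-\lambda\|s_*\|$ whp. Since $\mu-\lambda s_*\in\partial Q(s_*)$, it follows that whp

$$\mathcal A(\beta_*)\le\sup_s\{(\mu-\lambda s_*)^\top s-Q(s)\}=T,\qquad\text{and}\qquad F(\beta_*)=T+o_P(p). \tag{12}$$

*Part (a).* Let $\Delta_0$ be the projection of $\theta_0$ on $\theta^\perp$. By (9), $\|\Delta_0\|^2=x(1-x)+O(xp^{-1/4})$. Put $k=(p/x)\Delta_0-\|s_*\|h$ and $\Delta_*=\rho k/\|k\|$. Using $D/v+p/x=p/v$, we obtain

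$$\|k\|^2\doteq p^2(1-x)/x+pD/v=(p\rho/v)^2,\qquad h^\top k\doteq-p\|s_*\|.$$

So (11) holds. Also $\Delta_*^\top\Delta_0=(v/x)\|\Delta_0\|^2+o_P(v)$, so $\operatorname{pen}(\beta_*)$ is within $o_P(p)$ of a nonrandom number $P_*$.

The function $F+\operatorname{pen}$ is $(p/x)$-strongly convex whp. Its partial gradients at $\beta_*$ are

$$\zeta^\top s_*+(p/x)(1-v-\theta_0^\top\theta)\qquad\text{and}\qquad(G^\top s_*/\rho+p/x)\Delta_*-k.$$

Both are $o_P(p/\sqrt v)$ by (9) and (10).

Fix $\delta>0$ and consider the ball $\|\beta-\theta\|\le(1+\delta)\sqrt v$. Since $\|\beta_*-\theta\|=\sqrt v$, its boundary is at distance at least $\delta\sqrt v$ from $\beta_*$. By strong convexity and (12), whp $\mathcal A+\operatorname{pen}\ge\bar T+P_*+cp$ on the boundary, while its minimum over the ball is at most $\bar T+P_*+o_P(p)$. Gaussian comparison transfers both statements to $\ell(X\beta)+\operatorname{pen}$. By convexity, the global minimizer lies in the ball.

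*Part (b).* Take $\Delta_*=-\rho h/\|h\|$, which satisfies (11). Lemma 4(b) gives $D\ge(1+c)p$, so $G^\top s_*-\|s_*\|\|h\|\ge cp/\sqrt v$ whp. On the compact set $\{\|\Delta\|=(1+\delta)\rho,\ |\alpha-1|\le2r_n\}$ we therefore have

$$F(\beta)-F(\beta_*)\ge c\delta\rho p/\sqrt v-3r_n|\zeta^\top s_*|\ge c'p$$

whp, because $r_n(p+\sqrt n)=o(p)$. By Gaussian comparison, $\ell(X\beta)\ge\bar T+c'p/2$ on this set whp. Its minimum over the disc $\{\alpha=1-v,\ \|\Delta\|\le\rho\}$ is at most $\bar T+o_P(p)$.

For the pilot, symmetry gives

$$E(\bar m^\top\theta)=E\big(|\zeta_2-\zeta_1|;\ |\zeta_2-\zeta_1|>\sigma|\epsilon_2-\epsilon_1|\big)\ge c.$$

Hence $\hat m^\top\theta=1+O_P(n^{-1/2})$. The component of $\hat m$ orthogonal to $\theta$ is Gaussian, with norm at most $C\sqrt{p/n}$ whp. So whp the disc is feasible, and every feasible point with $\|\Delta\|\le2\rho$ has $|\alpha-1|\le2r_n$. By convexity, minimizers exist, and all of them have $\|\Delta\|<(1+\delta)\rho$ and $|\alpha-1|\le2r_n\to0$. ∎

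Parts (a), with $x=1$ and $\theta_0=0$, and (b) prove the first limit in (4).

### D. An information inequality

Let $u\asymp v_n$ with $\limsup u<1$, so that $nu^2/p=O(1)$. In this section the coefficient vector is random:

$$\tilde\theta=(\sqrt{1-u},\,b),\qquad b\sim N(0,tI_{p-1}),\qquad t=u/p.$$

Put $f(\nu)=\nu-1-\log\nu$ and

$$\Psi(x)=\min_{0<v\le1}\Big\{\frac p2f(v/x)+\int_0^v\frac{D(r)}{2r}\,dr\Big\}.$$

The minimizer is $v(x)$, and so $\Psi'(x)=p\{x-v(x)\}/(2x^2)$.

**Proposition 2.** $I(b;R\mid X)\le\Psi(u)+o(p)$.

*Proof.* We replace the unknown coefficients one at a time by isotropic noise. Each replacement has a one-sided cost, in the spirit of the interpolation of Guerra (2003).

Put $v=v(u)$ and $a=v/p$. Let $w_j$ be independent standard Gaussian vectors in $\mathbb R^n$, and let $\mu\sim N(0,qI_n)$. Define

$$H_k(q,r)=H(R\mid\mu,w_1,\dots,w_k),\qquad R=\operatorname{rank}\Big(\mu+\sqrt r\xi+\sum_{j\le k}b_jw_j+\sigma\epsilon\Big).$$

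We claim that for $q\ge(1-u)/2$ and $r>0$,

$$H_k(q,r)\le EH_{k-1}(q+b_k^2-a,\,r+a)+\tfrac12f(\nu)+Ct^2n,\qquad \nu=\frac vu\cdot\frac r{r+a}. \tag{13}$$

Let $\tilde\mu=\mu+b_kw_k$ and $s=\nabla_{\tilde\mu}\log P(R\mid\tilde\mu,w_1,\dots,w_{k-1})$, and put $\mathcal J=E\|s\|^2$. The likelihood score for $b_k$ is $w_k^\top s$, so its posterior density has mean Fisher information $1/t+E(w_k^\top s)^2$. A scalar density with Fisher information $J$ has entropy at least $\frac12\log(2\pi e/J)$ (Stam, 1959). With Jensen's inequality this gives

$$H_k(q,r)-EH_{k-1}(q+b_k^2,r)=I(b_k;R\mid\mu,w_1,\dots,w_k)\le\tfrac12\log\{1+tE(w_k^\top s)^2\}.$$

Given $(b_k,\tilde\mu,w_1,\dots,w_{k-1},R)$, the vector $w_k$ has mean $b_k\tilde\mu/(q+b_k^2)$ and covariance at most $I$. The scaling argument of Lemma 2, applied to $(\xi,\epsilon,b_1,\dots,b_{k-1})$, gives $E\{(\tilde\mu^\top s)^2\mid b_k\}\le C(n+p)$. Thus $E(w_k^\top s)^2\le\mathcal J+Ctn$.

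Next, apply Lemma 1 conditionally on $b_k,w_1,\dots,w_{k-1}$. The mean of $D_O(r)$ is $r\mathcal J$, and $D_O$ is nondecreasing, so

$$EH_{k-1}(q+b_k^2-a,r+a)-EH_{k-1}(q+b_k^2,r)\ge\tfrac12r\mathcal J\log(1+a/r)\ge\tfrac12\nu t\mathcal J.$$

Subtract the two displays and use $\log(1+y)\le\nu y+f(\nu)$ with $y=t\mathcal J+Ct^2n$. The unknown quantity $\mathcal J$ cancels, and (13) follows.

Start from $H(R\mid X)\le H_{p-1}(1-u-a,a)$ and iterate (13), stopping if $q$ falls below $(1-u)/2$. We have $a\le t$ and $Ee^{-y(b_k^2-t)}\le e^{y^2t^2}$ for $y\ge0$. By the maximal inequality, the probability of stopping is at most $e^{-cp/u^2}\le e^{-c'n}$. All the entropies lie in $[0,\log n!]$, so stopping contributes $o(1)$.

At step $i$ we have $r=ia$ and $f(\nu)\le f(v/u)+\log(1+1/i)$. Also $pt^2n=O(1)$. If the iteration is not stopped, it ends at $(q,r)=(S-v,v)$ with $S=\|\tilde\theta\|^2$. Since $H(R\mid X,b)=EH_0(S,0)$, Lemma 1 yields

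$$I(b;R\mid X)\le\frac p2f(v/u)+E\Big[\int_0^v\frac{D(S-r,r)}{2r}dr;\ S-v\ge\frac{1-u}2\Big]+O(\log p).$$

On the indicated event, $D(S-r,r)\le CD(r)$ by Lemma 3(a) and (6). By Lemma 4(b), the range $r\le\gamma v$ therefore contributes at most $C\sqrt\gamma\,p$.

For $r>\gamma v$, Lemma 2 gives $\sqrt{D(S-r,r)}\le\sqrt{D(r)}+C\sqrt n|S-1|$. Since $nE(S-1)^2=O(1)$, replacing $S$ by one on this range costs $O(\sqrt p\log(1/\gamma))$. Let $n\to\infty$ and then $\gamma\to0$. ∎

### E. Proof of Theorem 1

*Lower bound for rank estimators.* Keep the prior of Section D, and put $\theta=\tilde\theta/\|\tilde\theta\|$. Then $\|\tilde\theta\|-1=O_P(u/\sqrt p)=O_P(n^{-1/2})$. For the ranks, replacing $\theta$ by $\tilde\theta$ amounts to dividing the errors by $\|\tilde\theta\|$. By (1.1), the scale family of the errors is differentiable in quadratic mean. The two experiments are thus mutually contiguous, and statements holding whp transfer between them.

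For $0<x\le u$, split $b=b^{(x)}+\sqrt{x/p}\,\xi'$ into independent Gaussian parts, with $\xi'$ standard. Define

$$U_x=\operatorname{tr}\operatorname{Cov}(b\mid X,R,b^{(x)})\le x,\qquad m(x)=EU_x.$$

The function $m$ is nondecreasing. For any estimator $\hat b$ based on $(X,R,b^{(x)})$, Brascamp–Lieb bounds the posterior variance of $\|b-\hat b\|$ by $x/p$. Its posterior second moment is at least $U_x$. Hence

$$\|b-\hat b\|\ge\sqrt{U_x}-O_P(\sqrt{x/p}). \tag{14}$$

For any sequence $x\in[\gamma u,u]$, the vector $\theta_0=(\sqrt{1-u},b^{(x)})$ satisfies (9) whp. Proposition 1(a) and (14) then give

$$U_x\le v(x)+o_P(u),\qquad m(x)\le v(x)+o(u), \tag{15}$$

uniformly on $[\gamma u,u]$.

We now compare areas, as in Deshpande and Montanari (2014). Applying Lemma 1 to $b$, conditionally on $X$, gives

$$I(b;R\mid X)\ge\int_{\gamma u}^u\frac{p-1-pm(x)/x}{2x}\,dx.$$

By Lemma 4, $\Psi(\gamma u)\le\int_0^{\gamma u}D(r)/(2r)\,dr\le C\sqrt\gamma\,p$. Proposition 2 and the formula for $\Psi'$ therefore imply

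$$\int_{\gamma u}^u\frac{v(x)-m(x)}{x^2}\,dx\le C\sqrt\gamma+o(1).$$

By (15), the integral over $[\gamma u,(1-\eta)u]$ is at least $-o(1)$. On the remaining interval, $v(x)-m(x)\ge(1-\eta)v(u)-m(u)$. Letting $n\to\infty$, $\gamma\to0$ and $\eta\to0$ in that order gives $m(u)\ge v(u)-o(u)$.

Together with (15) and $U_u\le u$, this shows that $U_u=v(u)+o_P(u)$. Since $b^{(u)}=0$, (14) shows that every rank estimator has squared error at least $v(u)-o_P(u)$.

Finally, take $u=\min(Mv_n,1-1/M)$. If $v(u)\le v_n/(1+\delta)$, then Lemma 4(b) gives

$$1-v_n-2/M\le1-v_n/u\le D(v(u))/p\le(1-c\delta)(1-v_n),$$

where $c$ does not depend on $M$. This is false for a large constant $M$. So under the prior induced on $\mathbb S$, every rank estimator has squared error above $(1-\delta)v_n$ whp. Rotating this prior uniformly at random, and revealing the rotation, shows that the same holds under the uniform prior.

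*From ranks to the full data.* The following lemma completes the proof of (4). The use of Ramsey's theorem to obtain order invariance follows Moran, Snir and Manber (1985).

**Lemma 5.** *Fix $n$, a prior on $\theta$, and a loss with values in $[0,1]$. For any estimator based on $(X,y)$, the supremum over $g$ of its Bayes risk is at least the infimum of the Bayes risks of estimators based on $(X,R)$.*

*Proof.* Fix $\gamma>0$. Choose disjoint compact intervals $I_1<\dots<I_m$ such that the $z_i$ fall in $n$ distinct intervals with probability at least $1-\gamma$. Let $J$ be the set of occupied indices.

Given integers $a_1<\dots<a_m$, put $g^{-1}(z)=a_j+U_j+\eta(z-\min I_j)$ on $I_j$, where the $U_j$ are independent and uniform on $[0,1/2]$. For small $\eta$, extend this to an increasing homeomorphism. As $\eta\to0$, on the event above, the law of the responses given $(\theta,X,z)$ converges in total variation. In the limit each response is the integer attached to its interval plus an independent uniform variable.

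Thus each $n$-element set $A$ of integers defines a randomized rank estimator: feed the given estimator these integers, perturbed by uniforms and arranged according to $R$. Let $L(A,J)$ be its expected loss on the event that the occupied set is $J$.

Color $A$ by the vector $\{L(A,J)\}_J$, rounded to multiples of $\gamma/\binom mn$. There are finitely many colors. By Ramsey's theorem, we can choose $a_1,\dots,a_m$ so that all their $n$-element subsets have the same color. If $A_0$ is one such subset, the limiting risk averaged over $g$ is at least

$$\sum_JL(\{a_j:j\in J\},J)\ge\sum_JL(A_0,J)-\gamma.$$

The right side is at least the risk of a rank estimator minus $2\gamma$. ∎

*The posterior ball.* Work under the uniform prior. By the upper bound, some ball with center $\tilde c$ and squared radius $(1+\delta)v_n$ has posterior mass $1-o_P(1)$. By the lower bound, the largest posterior mass of a ball of squared radius $(1-\delta)v_n$ is $o_P(1)$. Hence $\hat r_B^2/v_n\to1$.

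The intersection of the first ball with the credible ball has mass at least $1-\alpha_0-o_P(1)$. Whp it lies in a ball of squared radius $(1+\delta)v_n-\|\hat\theta_B-\tilde c\|^2/4$. Therefore $\|\hat\theta_B-\tilde c\|^2\le8\delta v_n$ whp. Letting $\delta\to0$ and using the lower bound gives $\|\hat\theta_B-\theta\|^2/v_n\to1$.

By equivariance, the law of $(\|\hat\theta_B-\theta\|,\hat r_B)$ does not depend on $(\theta,g)$. The limits are therefore uniform, and the coverage equals the expected posterior mass of the ball. ∎

### F. Proof of Theorem 2 and Corollary 1

(a) By (6) and Lemma 4(a), $p\asymp nv_n/(\tau\bar\sigma)$. With $A=p\bar\sigma/n$, this reads $v_n\asymp A(\sigma+\sqrt{v_n})$. Hence

$$v_n\asymp A\sigma+A^2. \tag{16}$$

Expanding and using $p=O(n)$ gives (a).

(b) When $g$ is known, the observation is $z$. Lemma 1 applies with differential entropies, and $D^\circ$ takes the place of $D$. Since $D^\circ(v)\asymp nv/\tau^2$, Lemma 4 holds with $\sigma$ in place of $\bar\sigma$, and $v_n^\circ\asymp\sigma^2p/n$. The proof of (4), without Lemma 5, then needs four changes.

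1. Now $V(m)=U(z-m)$, where $e^{-U}$ is the density of $\sqrt v\xi+\sigma\epsilon$. Brascamp–Lieb for this density gives the first bound in Lemma 2. Because $\mu$ and $\hat\xi$ are independent, the third bound becomes $E(\mu^\top\hat\xi)^2\le D^\circ$. The last remainder in (10) becomes $O_P(\sqrt{p/v})$, which suffices for Proposition 1(a).
2. In Proposition 1(b), let $\hat m$ be the least squares estimator, whose error is $O_P(\sqrt v)$, and take $r_n=(v+1/p)^{-1/4}\sqrt v$. Then $r_n(p+\sqrt{p/v})=o(p)$, as required.
3. In Proposition 2, $H_k$ does not depend on $q$, and $s$ is independent of $w_k$. No stopping is needed, and the term $Ct^2n$ disappears.
4. Contiguity in Section E follows from $n\|\tilde\theta-\theta\|^2/\sigma^2=O_P(1)$ and the finite Fisher information for location.

This proves (4) for $v_n^\circ$. Since $D\le D^\circ$, we have $v_n^\circ\le v_n$.

If $n\sigma\to\infty$, Lemma 3(b) gives $D(v_n^\circ)\sim p(1-v_n^\circ)\ge D(v_n)$. By Lemma 4(b), $v_n^\circ/v_n\to1$.

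If $n\sigma$ is bounded along a subsequence, then $n\tau=O(1)$ at $v=v_n$, and $v_n\to0$. Lemmas 3(c) and 1 give

$$p\sim D(v_n)\le(1-c)D^\circ(v_n)\le(1-c)(v_n/v_n^\circ)\,p.$$

So the ratio stays bounded away from one along that subsequence.

(c) Part (a) gives $n\tau\to0$, so Lemma 3(d) applies.

For Corollary 1, part (a) shows that $\omega\to0$ in the first two regimes and $\omega\to1$ in the third. Now use Lemma 3(b), part (c), and the continuity of $J_\omega$ and $\kappa_\omega$. ∎

### G. Proof of Theorem 3

Use $\zeta$ and $W$ from Section C, with rows sorted by response. Put $d_i=\zeta_{[i+1]}-\zeta_{[i]}$ and $G_i=W_{[i+1]}-W_{[i]}$. Let $s_i=1$ if $d_i<0$ and $s_i=-1$ otherwise. For $\Delta\perp\theta$,

$$\Lambda(\theta+\Delta)-\Lambda(\theta)=-\sum_{d_i<0}G_i^\top\Delta+\sum_i(s_iG_i^\top\Delta-|d_i|)_+.$$

Let $N=\#\{i:d_i<0\}\le n$. Any given pair is ordered differently by $z$ and $\zeta$ with probability at most $C\sigma$, so $N=O_P(n\sigma/\bar\sigma)$. Whp, $\|\sum_{d_i<0}G_i\|\le C\sqrt{pN}$ and $\Lambda(\theta)\le2\sigma\sqrt N\|\epsilon\|\le C\sqrt{nN}$.

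Define $\Gamma(\beta)=\Lambda(\beta)-\Lambda(\theta)\,\bar m^\top\beta/\bar m^\top\theta$. The bounds on the pilot in Section C give, whp and for all $\Delta\perp\theta$,

$$\Gamma(\theta+\Delta)\ge\sum_i(s_iG_i^\top\Delta-|d_i|)_+-C\sqrt{pN}\,\|\Delta\|. \tag{17}$$

Let $r=L\sqrt{v_n}$ with $L\ge1$, and put $\pi_r=\min(1,r/\bar\sigma)$. Divide $[0,1]$ into $n$ equal bins. Call a bin *good* if it contains exactly two of the $z_i$ and their $\zeta$ values differ by at most $r/2$.

Two specified observations fall in a given bin with such close $\zeta$ values with probability of order $\pi_r/n^2$. Indeed, if $U$ is the difference of two uniform points in the bin, then $U+\sigma(\epsilon_1-\epsilon_2)$ is symmetric and log-concave with standard deviation of order $\bar\sigma$. For the lower bound, restrict both errors to $[-2,2]$, so that the Gaussian densities involved are bounded below.

The number $M$ of good bins thus has mean of order $n\pi_r$. Deleting an observation changes $M$ by at most one, and only if its bin holds at most three points, including a close pair. The Efron–Stein inequality gives $\operatorname{Var}M\le Cn\pi_r$. By (16), whp

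$$M\ge cn\pi_r\ge c'\min\big\{n,\ L\big(p+\sqrt{pn\sigma/\bar\sigma}\big)\big\}.$$

The good pairs are disjoint and adjacent in rank, so their vectors $s_iG_i$ are conditionally independent $N(0,2I)$. For a unit vector $w\perp\theta$, $P(s_iG_i^\top w\ge1)>0.23$. If $M\ge C_1p$, the Vapnik–Chervonenkis inequality shows that whp at least $M/5$ good pairs satisfy this inequality, simultaneously for every $w$. On $\|\Delta\|=r$, the right side of (17) is then at least $r(M/10-C\sqrt{pN})$.

Take $c_0$ small. For large $L$, both $M\ge C_1p$ and $M>10C\sqrt{pN}$ hold with limiting probability arbitrarily close to one. The function $\Gamma$ is convex and positively homogeneous, and $\Gamma(\theta)=0$. So every feasible $\beta$ with $\Gamma(\beta)\le0$, and in particular every minimizer, lies in the cone $\|\Delta\|<r\alpha$. Its direction is within $r$ of $\theta$. ∎
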